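# Diagonal cycles on modular curves modulo algebraic equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Ceresa cycle and the Gross–Kudla–Schoen cycle of $X_0(N)$, and of each of its Atkin–Lehner quotients, have infinite order modulo algebraic equivalence for all large $N$. More precisely, the Hecke translates of the Gross–Kudla–Schoen cycle generate a subgroup of rank at least $N^{2-\varepsilon}$ in the Griffiths group of the triple product.

## 1. Introduction and main theorems

### 1.1. Statement of the results

Let $N\geq 5$ be an integer and let $W$ be a group of Atkin–Lehner involutions of $X_0(N)$, possibly trivial. Set $X:=X_0(N)/W$, a curve over $\mathbb Q$. We assume that $X$ has positive genus and embed it in its Jacobian $J$ by means of the cusp $\infty$.

For $\emptyset\neq I\subseteq\{1,2,3\}$, let $\Delta_I$ be the image of the map $X\to X^3$ whose $i$-th coordinate is the identity if $i\in I$ and is $\infty$ otherwise. The *Gross–Kudla–Schoen cycle* ([GK1992], [GS1995]) and the *Ceresa cycle* ([Cer1983]) are the homologically trivial $1$-cycles
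$$\Delta:=\sum_I(-1)^{|I|-1}\Delta_I\ \text{ on }X^3,\qquad \mathrm{Cer}(X):=X-[-1]_*X\ \text{ on }J.$$
For a smooth projective variety $Y$, let $\mathrm{Griff}(Y)$ be the group of homologically trivial $1$-cycles on $Y_{\mathbb C}$ modulo algebraic equivalence.

**Theorem 1.1.** *There is an effectively computable $N_0$ such that, for $N\geq N_0$ and every $W$, the cycles $\Delta$ and $\mathrm{Cer}(X)$ have infinite order in $\mathrm{Griff}(X^3)$ and $\mathrm{Griff}(J)$ respectively. If $N$ is prime, it suffices that $N>6\cdot10^9$.*

A non-constant map of curves $C\to X$ sends $\mathrm{Cer}(C)$ to a non-zero multiple of $\mathrm{Cer}(X)$, up to algebraic equivalence. So the Ceresa cycle of any curve dominating $X$, such as $X_1(N)$ or $X(N)$, also has infinite order modulo algebraic equivalence.

Let $G(X)\subseteq\mathrm{Griff}(X^3)$ be the subgroup generated by the Hecke translates $(T_a\times T_b\times T_c)_*\Delta$ with $abc$ prime to $N$. All these cycles are defined over $\mathbb Q$.

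**Theorem 1.2.** *Let $\varepsilon>0$. If $N$ is large in terms of $\varepsilon$, then $\operatorname{rank}G(X)\geq N^{2-\varepsilon}$ for every $W$. For primes $N>6\cdot 10^9$ one has $\operatorname{rank}G(X)\gg N^2$.*

Both results follow from a statement about Galois cohomology. Let $\mathcal N$ be the set of normalized newforms of weight $2$ and level dividing $N$ which occur in the cohomology of $X$. Let $p$ be the smallest prime $\geq5$ not dividing $N$. The $p$-adic étale Abel–Jacobi image of $\Delta$ splits into components $\kappa(f,g,h)$ indexed by $\mathcal N^3$ (see Section 2.1). We call $(f,g,h)$ **generic** if neither $f$ nor $h$ has complex multiplication and no two of the three forms are equal or quadratic twists of each other.

**Theorem 1.3** (cf. Theorem 5.1). *Let $\varepsilon>0$ and let $N$ be large in terms of $\varepsilon$. For every $g\in\mathcal N$ there are at least $N^{1-\varepsilon}$ pairs $(f,h)\in\mathcal N^2$ such that $(f,g,h)$ is generic and $\kappa(f,g,h)$ has non-zero restriction to $G_{\mathbb Q_p}$.*

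No hypothesis on $L$-values, residual representations or slopes is made. Since $g$ is arbitrary, we also obtain the following.

**Corollary 1.4.** *Let $E/\mathbb Q$ be an elliptic curve and let $N$ be a multiple of its conductor, large in terms of $\varepsilon$. The cycles defined over $\mathbb Q$ generate a subgroup of rank at least $N^{1-\varepsilon}$ in $\mathrm{Griff}(X_0(N)\times E\times X_0(N))$.*

### 1.2. Relation to earlier work and outline of the proof

**Remark 1.5.** The closest results concern *rational* equivalence. Kerr–Li–Qiu–Yang [KLQY2024] proved that the Ceresa cycle of the modular curve of level $\Gamma_1(2N)\cap\Gamma(2)$ is non-torsion in the Chow group for large $N$. Lupoian–Rawson [LR2025] proved this for $X_0(N)$ with $N$ large, and for all non-hyperelliptic $X_0(N)$ of prime level. See also [Gru2026] for the Fricke quotients of prime level.

The arguments of [KLQY2024] and [LR2025] produce Chow–Heegner points of infinite order. Such points only detect the part of $H^3(X^3)$ of Hodge level one, and this is the part in which algebraically trivial cycles can have non-zero Abel–Jacobi image.

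**Remark 1.6.** Modulo *algebraic* equivalence, Ceresa's theorem [Cer1983] treats very general curves. Harris [Har1983] proved non-triviality for the Fermat quartic, which is $X_0(64)$, and Bloch [Blo1984] proved infinite order. As far as we know, all earlier results of this kind for $X_0(N)$ concern particular levels and their multiples.

Shnidman–Sweeting ([SS2026a], [SS2026b]) recently gave a criterion in terms of primes of bad reduction, which applies for instance to a positive proportion of plane curves of each degree $\geq 4$. Griffiths groups of infinite rank over $\bar{\mathbb Q}$ are constructed in [Sch1986] and [SS2026a]. In Theorem 1.2 the field of definition stays equal to $\mathbb Q$.

Our proof takes place at the prime $p$ of good reduction. In Section 2 we show that algebraically trivial cycles contribute nothing to generic components, following an idea of Bloch (see also [BST1997]).

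In Section 3 we express the $p$-adic Abel–Jacobi image of $\Delta$ through overconvergent differentials $F_\alpha\beta$, where $\alpha,\beta$ are cusp forms and $F_\alpha$ is the primitive of the $p$-depletion of $\alpha$. This formula is essentially the weight two case of a computation of Darmon–Rotger [DR2014, Section 3], based on Besser's theory [Bes2000a]. We prove it in the form needed here, which allows all slopes and all old vectors.

The new part is the non-vanishing of these differentials in cohomology. In Section 4 we show that, if a differential of this kind is exact, then it is killed modulo $p$ by $U_p^4$. The exponent does not depend on $N$. On the other hand, the first $N^{1-\varepsilon}$ Fourier coefficients of a cusp form on $X$ can be prescribed freely modulo $p$. In Section 5 we use this freedom to violate the congruence. Taking a commutator with $T_p^2$ removes the pairs $(f,h)$ which are twists of each other.

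### 1.3. Some remaining questions

For prime $N$, a positive proportion of the triple product $L$-functions have sign $-1$ (see [GK1992]). The conjectures of Beilinson and Bloch therefore predict a rank of order at least $N^3$ for the cycles defined over $\mathbb Q$. Our argument does not reach this order. It also does not treat small levels, the curves attached to non-split Cartan subgroups, or compact Shimura curves. We have not tried to optimize the numerical bound in Theorem 1.1.

### Notation and conventions

We fix embeddings of $\bar{\mathbb Q}$ in $\mathbb C$ and $\bar{\mathbb Q}_p$. We let $L$ be a sufficiently large finite extension of $\mathbb Q_p$, with ring of integers $\mathcal O_L$ and maximal ideal $\mathfrak p$, and we normalize $v(p)=1$ and $|p|=1/p$. All cohomology groups have coefficients in $L$, and Frobenius is extended $L$-linearly.

Implied constants are effective and depend at most on $\varepsilon$. We write $\tau(N)$ for the number of divisors of $N$. Note that $p\ll\log N$ and $|W|\leq\tau(N)\ll N^\varepsilon$.

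The curve $X_0(N)$ has a smooth proper model over $\mathbb Z_p$ (see [KM1985]). As $|W|$ is prime to $p$, its quotient $\mathcal X$ by $W$ is smooth, and taking the quotient commutes with reduction modulo $p$. The cusp $\infty$ is a section of $\mathcal X$ with local parameter $q$. We write $q$-expansions of differentials as $\sum a_nq^n\,dq/q$, and call a function or differential *integral* if its $q$-expansion has coefficients in $\mathcal O_L$. Congruences are between $q$-expansions.

## 2. Diagonal classes and algebraic equivalence

In this section we define the classes $\kappa(f,g,h)$ and reduce the statements on Griffiths groups to their non-vanishing.

### 2.1. The étale Abel–Jacobi map

Set
$$V:=H^1_{\text{ét}}(X_{\bar{\mathbb Q}},L),\qquad H:=H^1_{\mathrm{dR}}(X/L),\qquad S:=\mathrm{Fil}^1H=H^0(X_L,\Omega^1).$$
The operators $T_n$ with $(n,N)=1$ act semisimply on these spaces, and they are self-adjoint for the Poincaré pairing. For $f\in\mathcal N$, the projector $e_f$ onto the eigenspaces $V[f]$, $H[f]$, $S[f]$ is an $L$-linear combination of them. We have
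$$\dim H[f]=2\dim S[f]\leq2\tau(N),$$
and $V[f]$ is a sum of copies of the two-dimensional Galois representation $V_f$ attached to $f$.

For $Y/\mathbb Q$ smooth and projective of dimension $d$, the étale Abel–Jacobi map sends a homologically trivial $1$-cycle $Z$ to a class
$$\mathrm{AJ}(Z)\in H^1\big(\mathbb Q,H^{2d-3}_{\text{ét}}(Y_{\bar{\mathbb Q}},L(d-1))\big).$$
It is compatible with correspondences and with extension of the ground field.

The three push-forwards of $\Delta$ to $X^2$ vanish. Every Künneth component of $H^3(X^3)$ other than $V^{\otimes3}$ has a factor $H^2(X)$, and so is detected by one of these push-forwards. Hence
$$\kappa:=\mathrm{AJ}(\Delta)\in H^1(\mathbb Q,V^{\otimes3}(2)).$$
Since $\Delta$ is invariant under permutations of the factors, $\kappa$ takes values in the alternating tensors.

**Definition 2.1.** We set $\kappa(f,g,h):=(e_f\otimes e_g\otimes e_h)\kappa$.

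### 2.2. Generic triples

We say that $f'\in\mathcal N$ is a *twist* of $f\in\mathcal N$ if $a_\ell(f')=\chi(\ell)a_\ell(f)$ for almost all primes $\ell$, where $\chi$ is a Dirichlet character with $\chi^2=1$. The trivial character is allowed. By strong multiplicity one, $\chi$ is then unramified outside $N$ and the equality holds for all $\ell\nmid N$. In particular
$$a_p(f')^2=a_p(f)^2.\tag{2.1}$$

**Lemma 2.2.** *Let $(f,g,h)$ be generic and let $C$ be a smooth projective curve over a number field $K$. Every $G_K$-equivariant map $H^1_{\text{ét}}(C_{\bar{\mathbb Q}},L(1))\to V_f\otimes V_g\otimes V_h(2)$ is zero.*

*Proof.* Extend scalars to $\bar{\mathbb Q}_p$. The Zariski closure of the image of $G_{\mathbb Q}$ in $\mathrm{GL}(V_f)\times\mathrm{GL}(V_g)\times\mathrm{GL}(V_h)$ is reductive. Let $\mathfrak s$ be the derived algebra of its Lie algebra. On each of the three representations, $\mathfrak s$ acts either trivially or through exactly one simple ideal, isomorphic to $\mathfrak{sl}_2$. The second case holds for $V_f$ and $V_h$, because the representation of a non-CM form is absolutely irreducible on every open subgroup ([Rib1977, Section 4]).

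Suppose that the same ideal acts non-trivially on two of the three representations, say $V_1$ and $V_2$. Then $\mathrm{Hom}_{\mathfrak s}(V_1,V_2)$ is a $G_{\mathbb Q}$-stable line, so $V_2\cong V_1\otimes\chi$ for a character $\chi$. Comparing determinants gives $\chi^2=1$, which contradicts genericity.

Therefore $\mathfrak s$ contains a copy of $\mathfrak{sl}(V_f)\times\mathfrak{sl}(V_h)$ acting trivially on $V_g$. A $G_K$-stable subspace of $V_f\otimes V_g\otimes V_h$ is stable under $\mathfrak s$. It thus has the form $V_f\otimes V'\otimes V_h$, with $V'\subseteq V_g$ stable under $G_K$. If $V'\neq0$, this subspace has at least three distinct Hodge–Tate weights at a place above $p$. A quotient of the first cohomology of a curve has at most two. ∎

**Proposition 2.3.** *Let $Z$ be a homologically trivial $1$-cycle on $Y/\mathbb Q$ which is torsion in $\mathrm{Griff}(Y)$. Let $(f,g,h)$ be generic and let*
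$$u:H^{2d-3}_{\text{ét}}(Y_{\bar{\mathbb Q}},L(d-1))\to V[f]\otimes V[g]\otimes V[h](2)$$
*be $G_{\mathbb Q}$-equivariant. Then $u_*\mathrm{AJ}(Z)=0$.*

*Proof.* A non-zero multiple $mZ$ is algebraically trivial over $\mathbb C$, hence over $\bar{\mathbb Q}$ by specialization. So over some number field $K$ it is rationally equivalent to a sum of cycles $\Gamma_*D$, where $D$ is a divisor of degree zero on a smooth projective curve $C$ and $\Gamma$ is a correspondence.

The class $u_*\mathrm{AJ}(\Gamma_*D)$ is the image of $\mathrm{AJ}(D)$ under $u\circ\Gamma_*$, and this map is zero by Lemma 2.2. Finally, restriction from $G_{\mathbb Q}$ to $G_K$ is injective on cohomology with coefficients in an $L$-vector space. ∎

**Corollary 2.4.** *Let $n(X)$ be the number of generic triples with $\kappa(f,g,h)\neq0$. Then $\operatorname{rank}G(X)\geq n(X)$. If $n(X)>0$, then $\Delta$ and $\mathrm{Cer}(X)$ have infinite order modulo algebraic equivalence.*

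*Proof.* By Proposition 2.3, the generic components of $\mathrm{AJ}$ define a homomorphism from $G(X)$ to an $L$-vector space. The $L$-span of its image is stable under the projectors $e_f\otimes e_g\otimes e_h$. It therefore contains all the generic $\kappa(f,g,h)$, and the non-zero ones are linearly independent. This gives the rank bound. The assertion on $\Delta$ is a direct case of Proposition 2.3.

For the Ceresa cycle we argue as in [CvG1993]. Let $\sigma:X^3\to J$ be the sum map, so that $\sigma_*\Delta=[3]_*X-3[2]_*X+3X$. By [Bea1986], we can write $X=\sum_{j\geq0}X_{(j)}$ in $\mathrm{CH}_1(J)_{\mathbb Q}$ with $[n]_*X_{(j)}=n^{j+2}X_{(j)}$. Now $[n]_*$ acts by $n^2$ on the target of the cycle class map and by $n^3$ on the target of $\mathrm{AJ}$. Hence $X_{(j)}$ is homologically trivial for $j\geq1$, and $\mathrm{AJ}(X_{(j)})=0$ for $j\geq2$. It follows that
$$\sigma_*\kappa=6\,\mathrm{AJ}(X_{(1)})=3\,\mathrm{AJ}(\mathrm{Cer}(X)).$$
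On $V^{\otimes3}(2)$, the map $\sigma_*$ is the exterior product, which is an isomorphism on alternating tensors. So $\kappa$ is the image of $\mathrm{AJ}(\mathrm{Cer}(X))$ under an equivariant map, and Proposition 2.3 applies again. ∎

### 2.3. Counting the exceptional newforms

For $g\in\mathcal N$, let $\mathcal B(g)\subseteq\mathcal N$ consist of the twists of $g$ and the forms with complex multiplication. Put $b(g):=\sum_{f\in\mathcal B(g)}\dim S[f]$.

**Lemma 2.5.** *We have $b(g)\ll N^{1/2+\varepsilon}$. If $N$ is prime, then $b(g)=1$.*

*Proof.* Since $\dim S[f]\leq\tau(N)$, it suffices to count newforms. There are at most $2\tau(N)$ characters $\chi$ unramified outside $N$ with $\chi^2=1$, which bounds the number of twists.

By [Rib1977, Section 3], a CM form in $\mathcal N$ comes from a Hecke character $\psi$ of type $(1,0)$ of an imaginary quadratic field $K$. Its conductor $\mathfrak m$ satisfies $|D_K|\,\mathrm{Nm}(\mathfrak m)\mid N$, so there are $O(N^\varepsilon)$ possible pairs $(K,\mathfrak m)$. Write $\psi((a))=a\chi(a)$, with $\chi$ a character of $(\mathcal O_K/\mathfrak m)^\times$. Each $\chi$ arises from at most $h_K$ characters $\psi$.

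Let $m\mathbb Z=\mathfrak m\cap\mathbb Z$, so that $m^2\geq\mathrm{Nm}(\mathfrak m)$. Triviality of the nebentypus prescribes $\chi$ on $(\mathbb Z/m)^\times$. Using $h_K\ll|D_K|^{1/2+\varepsilon}$, we find that the number of $\psi$ for a given pair is at most
$$h_K\,\mathrm{Nm}(\mathfrak m)/|(\mathbb Z/m)^\times|\ll N^{1/2+\varepsilon}.$$

If $N$ is prime, all forms in $\mathcal N$ have level exactly $N$. Twisting one of them by a quadratic character ramified at $N$ gives level divisible by $N^2$. So there are no non-trivial twists in $\mathcal N$, and no CM forms. ∎

## 3. The $p$-adic Abel–Jacobi map

In this section we relate the restriction of $\kappa$ to $G_{\mathbb Q_p}$ to explicit overconvergent differentials. Signs that depend only on conventions are written $\pm$.

### 3.1. Finite polynomial cohomology

Let $\mathcal Y$ be a smooth $\mathbb Z_p$-scheme and let $P\in1+zL[z]$. Besser's groups $H^i_P(\mathcal Y,n)$ are the cohomology groups of the mapping fibre of
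$$P(\varphi):\mathrm{Fil}^nR\Gamma_{\mathrm{dR}}(\mathcal Y_{\mathbb Q_p})\to R\Gamma_{\mathrm{rig}}(\mathcal Y_{\mathbb F_p}).$$
They are contravariant in $\mathcal Y$ and have cup products
$$H^i_P(\mathcal Y,n)\times H^j_Q(\mathcal Y,m)\to H^{i+j}_{P*Q}(\mathcal Y,n+m),$$
where the roots of $P*Q$ are the products of a root of $P$ and a root of $Q$. The group $H^i_{\mathrm{fp}}(\mathcal Y,n)$ is the limit over those $P$ whose roots are Weil numbers of absolute value $p^{i/2}$. We use the following facts from [Bes2000a]; see also [BLZ2016].

**(i)** If $\mathcal Y$ is proper, there is an exact sequence
$$0\to H^{i-1}_{\mathrm{dR}}/\mathrm{Fil}^n\xrightarrow{\ \iota\ }H^i_{\mathrm{fp}}(\mathcal Y,n)\to\mathrm{Fil}^nH^i_{\mathrm{dR}}\to0 .$$
At level $P$, the class $\iota(x)$ is the image of $P(\varphi)x\in H^{i-1}_{\mathrm{rig}}$. For a curve this gives a trace $\mathrm{tr}:H^3_{\mathrm{fp}}(\mathcal Y,2)\cong L$. If $\tilde\eta\in H^1_{\mathrm{fp}}(\mathcal Y,0)$ lifts $\eta$, then $\mathrm{tr}(\tilde\eta\cup\iota(x))=\pm\langle\eta,x\rangle$.

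**(ii)** Let $\mathcal Y$ be proper of relative dimension $3$. Let $Z=\sum n_j\mathcal Z_j$ be a homologically trivial combination of smooth proper relative curves. The restriction of $\mathrm{AJ}(Z)$ to $G_{\mathbb Q_p}$ has a Bloch–Kato logarithm in $(\mathrm{Fil}^2H^3_{\mathrm{dR}})^\vee$, and
$$\log\mathrm{AJ}(Z)(\omega)=\pm\sum n_j\,\mathrm{tr}(\tilde\omega|_{\mathcal Z_j})$$
for any lift $\tilde\omega\in H^3_{\mathrm{fp}}(\mathcal Y,2)$ of $\omega$. This is [Bes2000a, Theorem 1.2], combined with the comparison of the syntomic and étale Abel–Jacobi maps ([Bes2000b, Section 9], [BLZ2016, Section 3.1]).

**(iii)** Let $\mathcal A$ be a smooth affine curve with an overconvergent Frobenius lift $\varphi$. Let $\mathcal O^\dagger$ and $\Omega^\dagger$ be its overconvergent functions and differentials.

- The group $H^1_P(\mathcal A,1)$ consists of the pairs $(\alpha,F)$, where $\alpha$ is an algebraic differential with logarithmic poles at infinity, $F\in\mathcal O^\dagger$ and $dF=P(\varphi)\alpha$. Pull-back to a section fixed by $\varphi$ is evaluation of $F$.
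- We have $H^2_P(\mathcal A,2)=\Omega^\dagger/d\mathcal O^\dagger$.
- If $(P*Q)(xy)=a(x,y)P(x)+b(x,y)Q(y)$, then
$$(\alpha,F)\cup(\beta,F')=\pm\big[a\cdot(F\otimes\beta)-b\cdot(\alpha\otimes F')\big],\tag{3.1}$$
where the monomial $x^iy^j$ sends $u\otimes u'$ to $\varphi^i(u)\,\varphi^j(u')$.

By (i), each $\alpha\in S$ has a unique lift $\tilde\alpha\in H^1_{\mathrm{fp}}(\mathcal X,1)$ with $\infty^*\tilde\alpha=0$. Also $\iota:H\to H^2_{\mathrm{fp}}(\mathcal X,2)$ is an isomorphism.

**Definition 3.1.** The bilinear map $\xi:S\times S\to H$ is defined by $\iota(\xi(\alpha,\beta))=\tilde\alpha\cup\tilde\beta$.

**Lemma 3.2.** *Let $\alpha\in S[g]$ and $\beta\in S[h]$. If $e_f\xi(\alpha,\beta)\neq0$, then $\kappa(f,g,h)$ has non-zero restriction to $G_{\mathbb Q_p}$.*

*Proof.* Choose $\eta\in H[f]$ with $\langle\eta,\xi(\alpha,\beta)\rangle\neq0$, and lift it to $\tilde\eta\in H^1_{\mathrm{fp}}(\mathcal X,0)$. We have $\infty^*\tilde\eta=0$, since $H^1_{\mathrm{fp}}(\operatorname{Spec}\mathbb Z_p,0)=0$.

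The class $\mathrm{pr}_1^*\tilde\eta\cup\mathrm{pr}_2^*\tilde\alpha\cup\mathrm{pr}_3^*\tilde\beta$ lifts $\eta\otimes\alpha\otimes\beta\in\mathrm{Fil}^2H^3_{\mathrm{dR}}(X^3)$. It restricts to zero on $\Delta_I$ for $|I|<3$, because one coordinate is then constant and equal to $\infty$. By (ii) and (i),
$$\log\kappa\,(\eta\otimes\alpha\otimes\beta)=\pm\,\mathrm{tr}(\tilde\eta\cup\tilde\alpha\cup\tilde\beta)=\pm\langle\eta,\xi(\alpha,\beta)\rangle\neq0.$$
By self-adjointness of the Hecke operators, the left side depends only on $\kappa(f,g,h)$. ∎

### 3.2. Overconvergent differentials

Let $\mathcal X_1$ be the model of $X_1(N)$ over $\mathbb Z_p$ classifying embeddings of $\mu_N$. We pull differentials back along $\mathcal X_1\to\mathcal X$ without changing notation.

Let $\mathcal A\subset\mathcal X_1$ be the affine open where the Eisenstein series $E_{p-1}$ is invertible. For rational $0\leq r<1$, let $\mathcal A(r)$ be the affinoid defined by $v(E_{p-1})\leq r$. Then $\mathcal O^\dagger$ and $\Omega^\dagger$ consist of the functions and differentials defined on $\mathcal A(r)$ for some $r>0$. We put $H^1_{\mathrm{rig}}:=\Omega^\dagger/d\mathcal O^\dagger$, a finite-dimensional space.

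The canonical subgroup gives a Frobenius lift $\varphi$, which we normalize so that it fixes $\infty$ and sends $q$ to $q^p$. For $r<1/(p+1)$ it is a finite flat map $\mathcal A(r)\to\mathcal A(pr)$ of degree $p$, and it multiplies $v(E_{p-1})$ by $p$ ([Kat1973, Section 3.10], [Buz2003, Section 3]).

Let $U$ be the trace along $\varphi$ on differentials. It preserves exact differentials, and
$$U\Big(\sum a_nq^n\tfrac{dq}q\Big)=\sum a_{pn}q^n\tfrac{dq}q,\qquad\varphi\Big(\sum a_nq^n\tfrac{dq}q\Big)=p\sum a_nq^{pn}\tfrac{dq}q .$$
Thus $U\varphi=p$, and $U=p\varphi^{-1}$ is bijective on $H^1_{\mathrm{rig}}$. We also set $U:=p\varphi^{-1}$ on $H$, where $\varphi$ is the crystalline Frobenius. The restriction map $\rho:H\to H^1_{\mathrm{rig}}$ commutes with $\varphi$ and $U$. On $H$, Frobenius commutes with the Hecke operators, and the Eichler–Shimura relation reads
$$UT_p=U^2+p.\tag{3.2}$$

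### 3.3. The cup product on the ordinary locus

For $g\in\mathcal N$ put $P_g(z):=1-a_p(g)z/p+z^2/p$. By (3.2), $P_g(\varphi)$ kills $H[g]$.

Let $\alpha\in S[g]$. Since $T_p\alpha=U\alpha+\varphi\alpha$ on $q$-expansions, the differential $P_g(\varphi)\alpha=\alpha-p^{-1}\varphi U\alpha$ is the $p$-depletion of $\alpha$. Its class is zero, so it has a unique primitive $F_\alpha\in\mathcal O^\dagger$ vanishing at $\infty$, namely
$$F_\alpha=\sum_{p\nmid n}\frac{a_n(\alpha)}n\,q^n.$$
By (iii), the restriction of $\tilde\alpha$ to $\mathcal A$ is the pair $(\alpha,F_\alpha)$.

**Proposition 3.3** (cf. [DR2014, Section 3]). *For $\alpha\in S[g]$ and $\beta\in S[h]$ we have, in $H^1_{\mathrm{rig}}$,*
$$\big[(U^2-1)(F_\alpha\beta)\big]=\pm\,\rho\big(U^2\,(P_g*P_h)(\varphi)\,\xi(\alpha,\beta)\big),$$
*with a universal sign.*

*Proof.* Put $\lambda=a_p(g)/p$, $\lambda'=a_p(h)/p$, $z=xy$ and $R=1-z^2/p^2$. Define
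$$A=x(\lambda-\lambda'z/p)-x^2R/p,\qquad B=y(\lambda'-\lambda z/p)-y^2R/p.$$
Then
$$(P_g*P_h)(xy)=\big(R\,P_h(y)+B\big)P_g(x)+A\,P_h(y).$$
Indeed, both sides expand to
$$1-\lambda\lambda'z+\Big(\frac{\lambda^2+\lambda'^2}p-\frac2{p^2}\Big)z^2-\frac{\lambda\lambda'}{p^2}z^3+\frac{z^4}{p^4}.$$
By (i) and (3.1), the class $\pm\rho\big((P_g*P_h)(\varphi)\xi(\alpha,\beta)\big)$ is represented by
$$R(\varphi)\big(F_\alpha\cdot P_h(\varphi)\beta\big)+B\cdot(F_\alpha\otimes\beta)-A\cdot(\alpha\otimes F_\beta).$$

For $k\geq1$, the differentials $F_\alpha\cdot\varphi^k\beta$ and $F_\beta\cdot\varphi^k\alpha$ involve only exponents prime to $p$. They are killed by $U$, so their classes vanish. Every monomial $x^iy^j$ of $B$ has $j>i$, and every monomial of $A$ has $i>j$. Hence the last two terms above have trivial class. For the same reason we may replace $P_h(\varphi)\beta$ by $\beta$ in the first term. It remains to note that $U^2R(\varphi)=U^2-1$ on $H^1_{\mathrm{rig}}$. ∎

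## 4. Denominators of overconvergent primitives

In this section we show that exactness forces a congruence whose depth does not depend on $N$. Estimates of this type for primitives are familiar from Kedlaya's work on point counting [Ked2001].

### 4.1. Norms on supersingular annuli

The Hasse invariant has simple zeros. So the residue disc of each supersingular point $s$ of $\mathcal X_1$ has a parameter $t_s$ with $v(t_s)=v(E_{p-1})$.

A function on $\mathcal A(r)$ has a Laurent expansion $\sum_nc_{s,n}t_s^n$ on the annulus $0<v(t_s)\leq r$. A differential has an expansion $\sum_nc_{s,n}t_s^n\,dt_s/t_s$. In both cases we put
$$\|\cdot\|_r:=\sup_{s,n}|c_{s,n}|\,p^{-rn},\qquad\|\cdot\|_0:=\sup_{s,n}|c_{s,n}|.$$
For $0\leq r\leq r'$ we have $\|\cdot\|_r\leq\max(\|\cdot\|_0,\|\cdot\|_{r'})$.

The special fibre of $\mathcal A$ is smooth and geometrically irreducible. A non-zero function or differential on it therefore has non-zero expansion at $\infty$ and at each $s$. It follows that $\|\cdot\|_0$ is the norm defined by the integral model of $\mathcal A(0)$, and that it equals the supremum norm of the $q$-expansion. In particular, an integral $\beta\in S$ satisfies $\|\beta\|_r\leq1$ for all $r$, because it has no poles.

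**Lemma 4.1.** *Let $0<r<1/(p+1)$. For differentials $\eta'$ on $\mathcal A(pr)$ and $\eta$ on $\mathcal A(r)$ we have*
$$\|\varphi\eta'\|_r\leq\|\eta'\|_{pr},\qquad\|U\eta\|_{pr}\leq\|\eta\|_r.$$

*Proof.* Frobenius permutes the supersingular points. So $\varphi$ restricts to a finite map of degree $p$ from the annulus at $s$ to the annulus at some $s'$. Write $t=t_s$, $t'=t_{s'}$ and $u=\varphi(t')$. On the circle $v(t)=r$, the function $u$ has constant absolute value $p^{-pr}$, and so $|t\,(du/dt)/u|\leq1$ there. The first inequality follows, since $\varphi(t'^n\,dt'/t')=u^n\,du/u$.

Next, $U$ preserves residues on these annuli. Indeed it preserves exact differentials, and it sends $dt/t$ to $d\log\mathrm{Nm}(t)$, which has residue $1$ because $|\mathrm{Nm}(t)|=|t'|$. Hence
$$c_{s',n}(U\eta)=\mathrm{Res}\,(t'^{-n}U\eta)=\mathrm{Res}\,(u^{-n}\eta).$$
This has absolute value at most $p^{prn}\|\eta\|_r$. ∎

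### 4.2. A congruence satisfied by exact differentials

**Definition 4.2.** Let $\Lambda$ be the $\mathcal O_L$-module of integral differentials $\eta$ on $\mathcal A(1/p^3)$ with $\|\eta\|_{1/p^3}\leq p^3$.

The operator $U$ preserves integrality, so Lemma 4.1 shows that $U\Lambda\subseteq\Lambda$.

**Lemma 4.3.** *If $\alpha\in S[g]$ and $\beta\in S$ are integral, then $F_\alpha\beta\in\Lambda$.*

*Proof.* Let $r=1/(2p^2)$. Both $r$ and $pr$ are less than $1/(p+1)$. By Lemma 4.1, $dF_\alpha=P_g(\varphi)\alpha$ is defined on $\mathcal A(r)$ and satisfies $\|dF_\alpha\|_r\leq p$.

Let $b_n$ be the Laurent coefficients of $F_\alpha$ at a supersingular point. As $F_\alpha$ is integral, $|b_n|\leq1$ for all $n$. The bound on $dF_\alpha$ gives $|b_{-n}|\leq n\,p^{1-rn}$ for $n>0$. Since $1/p^3<r$, the function $F_\alpha$ extends to $\mathcal A(1/p^3)$.

For $0<n\leq p^3$ we have $|b_{-n}|\,p^{n/p^3}\leq p$. For $n=p^3y$ with $y>1$ we have
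$$|b_{-n}|\,p^{n/p^3}\leq p^4\,y\,p^{-(p/2-1)y}\leq p^4\,y\,p^{-y}\leq p^3 .$$
Thus $\|F_\alpha\|_{1/p^3}\leq p^3$. Multiplication by $\beta$ does not increase this norm or the norm $\|\cdot\|_0$. ∎

**Proposition 4.4.** *If $\eta\in\Lambda$ has trivial class in $H^1_{\mathrm{rig}}$, then $U^4\eta\equiv0\pmod{\mathfrak p}$.*

*Proof.* By Lemma 4.1, $U^2\eta$ is defined on $\mathcal A(1/p)$ and $\|U^2\eta\|_{1/p}\leq p^3$. Its Laurent coefficients therefore satisfy
$$|c_{s,-n}|\leq\min(1,p^{3-n/p})\qquad(n>0).$$
Write $U^2\eta=dF$, with $F\in\mathcal O^\dagger$ and $F(\infty)=0$. The coefficient of $t_s^{-n}$ in $F$ is $-c_{s,-n}/n$. If $v(n)\leq1$, its absolute value is at most $p$. If $v(n)=k\geq2$, it is at most $p^{k+3-p^{k-1}}\leq1$, since $p\geq5$.

We claim that $\|F\|_0\leq p$. If not, rescale $F$ to have norm $1$. Its reduction is a non-zero regular function on the special fibre of $\mathcal A$. By the estimate just proved, this function has no pole at any supersingular point, so it is constant. This is impossible, because it vanishes at $\infty$.

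The $m$-th coefficient of $U^4\eta$ is $p^2m\cdot a_{p^2m}(F)$, which lies in $p\mathcal O_L$ by the claim. ∎

## 5. The non-vanishing theorem

We now combine the two previous sections to produce many non-zero generic classes.

### 5.1. Statement and consequences

Put
$$\mu:=\Big\lfloor\frac N{15\,p^{11}\,|W|}\Big\rfloor,\qquad\delta:=\max_{h\in\mathcal N}\dim S[h]\leq\tau(N).$$

**Theorem 5.1.** *For every $g\in\mathcal N$ there are at least $(\mu-3b(g))/\delta$ forms $h\in\mathcal N$ with the following property: for some $f\in\mathcal N$, the triple $(f,g,h)$ is generic and $\kappa(f,g,h)$ has non-zero restriction to $G_{\mathbb Q_p}$.*

The proof occupies Sections 5.2 and 5.3. We first deduce the results of the introduction.

*Proof of Theorems 1.1, 1.2 and 1.3.* For large $N$ we have $\mu\gg N^{1-\varepsilon}$ and $\delta\ll N^\varepsilon$, while $b(g)\ll N^{1/2+\varepsilon}$ by Lemma 2.5. Since $\varepsilon$ is arbitrary, Theorem 1.3 follows.

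Lemma 5.2 below gives $\dim S\geq N/(15p|W|)-1$, so $|\mathcal N|\gg N^{1-\varepsilon}$. Summing over $g$, we get $n(X)\geq N^{2-\varepsilon}$ for large $N$. Now apply Corollary 2.4.

If $N>6\cdot10^9$ is prime, then $p=5$, $|W|\leq2$ and $b(g)=\delta=1$. Since $30\cdot5^{11}<1.5\cdot10^9$, we have $\mu\geq4$. Therefore
$$n(X)\geq(N/150-1)(\mu-3),$$
which is positive and $\gg N^2$. ∎

*Proof of Corollary 1.4.* Take $W$ trivial and let $g$ be the newform of $E$. Composing the degeneracy maps with a modular parametrization gives maps $\pi_i:X_0(N)\to E$ over $\mathbb Q$. The push-forwards $\pi_{i*}$ are jointly injective on $V[g]$.

So, for each pair $(f,h)$ given by Theorem 1.3, some $(1\otimes\pi_{i*}\otimes1)\kappa(f,g,h)$ is non-zero. The argument of Corollary 2.4 then applies to the cycles $(T_a\times\pi_i\times T_c)_*\Delta$. ∎

### 5.2. Cusp forms with prescribed leading term

The next lemma uses Ogg's method of counting supersingular points [Ogg1974].

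**Lemma 5.2.** *For every integer $n$ with $1\leq n<N/(15p|W|)$, there is an integral $\beta\in S$ with*
$$\beta\equiv(q^n+\text{higher terms})\,dq/q\pmod{\mathfrak p}.$$

*Proof.* Regular differentials on $\mathcal X_{\mathbb F_p}$ lift to $\mathcal X$. If there is no such $\beta$, Riemann–Roch therefore gives a function on $\mathcal X_{\mathbb F_p}$, defined over $\mathbb F_p$, whose only pole is at $\infty$ and has order $n$. Its pull-back to $X_0(N)_{\mathbb F_p}$ has degree $n|W|$ and has poles only at cusps.

Every supersingular elliptic curve has a model over $\mathbb F_{p^2}$ on which Frobenius is a scalar. Hence all supersingular points of $X_0(N)$ are defined over $\mathbb F_{p^2}$. By the mass formula there are at least $(p-1)N/12$ of them. Our function maps them to $\mathbb F_{p^2}$, so
$$(p-1)N/12\leq n|W|p^2.$$
As $p\geq5$, this gives $n\geq N/(15p|W|)$, a contradiction. ∎

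**Lemma 5.3.** *For every $g\in\mathcal N$ there is an integral $\alpha\in S[g]$ with $a_1(\alpha)=1$.*

*Proof.* Let $M$ be the level of $g$. The $g$-eigenspace of level $N$ has a basis $g_d(z):=d\,g(dz)$, for $d\mid N/M$. By [AL1970], the involution at a prime $\ell\mid N$ sends $g_d$ to $\pm g_{d'}$, with a sign independent of $d$. Here $d'$ is obtained from $d$ by replacing its $\ell$-part $\ell^i$ with $\ell^{c-i}$, where $\ell^c\,\|\,N/M$.

Let $W_0\subseteq W$ be the stabilizer of the line spanned by $g_1$. Its elements involve only primes not dividing $N/M$, so they act on the eigenspace by scalars. These scalars equal $1$, because $S[g]\neq0$. The sum $\alpha:=\sum_{w\in W/W_0}w(g_1)$ is $W$-invariant, and it equals $g_1$ plus a signed sum of forms $g_d$ with $d>1$. ∎

### 5.3. Conclusion of the proof

Fix $g\in\mathcal N$ and choose $\alpha$ as in Lemma 5.3. Then $F:=F_\alpha$ is integral and $F=q+O(q^2)$. For $\beta\in S$ put
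$$\Psi(\beta):=(U^2-1)(F\beta).$$
Define a linear map $\mathsf M:S\to H$ by
$$\mathsf M(\beta):=\pm\,U^2(P_g*P_h)(\varphi)\,\xi(\alpha,\beta)\qquad(\beta\in S[h]),$$
with the sign of Proposition 3.3. Thus $[\Psi(\beta)]=\rho(\mathsf M\beta)$ for all $\beta\in S$. We consider the commutator
$$\mathsf C:=T_p^2\,\mathsf M-\mathsf M\,T_p^2:S\to H.$$

**Proposition 5.4.** *The rank of $\mathsf C$ is at least $\mu$.*

*Proof.* For integral $\beta\in S$, set
$$\Theta(\beta):=(U^2+p)^2\,\Psi(\beta)-U^2\,\Psi(T_p^2\beta).$$
By Lemma 4.3 and the stability of $\Lambda$ under $U$, we have $\Theta(\beta)\in\Lambda$. By (3.2), its class is $\rho(U^2\mathsf C\beta)$. So if $\mathsf C\beta=0$, Proposition 4.4 gives $U^4\Theta(\beta)\equiv0\pmod{\mathfrak p}$. Since $T_p\beta\equiv U\beta$, we can write
$$U^4\Theta(\beta)\equiv(U^{10}-U^8)(F\beta)-(U^8-U^6)(F\cdot U^2\beta)\pmod{\mathfrak p}.\tag{5.1}$$

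For $1\leq m\leq\mu$, Lemma 5.2 provides an integral $\beta_m\in S$ whose reduction has leading term $q^{p^{10}m-1}\,dq/q$. These forms are linearly independent. We show that $\mathsf C$ is injective on their span.

Suppose that $\beta=\sum c_m\beta_m$ is non-zero and $\mathsf C\beta=0$. After scaling, all the $c_m$ lie in $\mathcal O_L$ and at least one is a unit. Let $m$ be the least index for which $c_m$ is a unit. Modulo $\mathfrak p$ we then have:

- $F\beta$ has leading term $c_m\,q^{p^{10}m}\,dq/q$;
- $U^2\beta$ involves only exponents $\geq p^8m$, so $F\cdot U^2\beta$ involves only exponents $>p^8m$.

The coefficient of $q^m\,dq/q$ on the right side of (5.1) is
$$a_{p^{10}m}(F\beta)-a_{p^8m}(F\beta)-a_{p^8m}(F\cdot U^2\beta)+a_{p^6m}(F\cdot U^2\beta)\equiv c_m\pmod{\mathfrak p}.$$
This is a unit, which contradicts $U^4\Theta(\beta)\equiv0$. ∎

*Proof of Theorem 5.1.* Let $S'\subseteq S$ and $H'\subseteq H$ be the sums of the eigenspaces of the forms outside $\mathcal B(g)$. They have codimensions $b(g)$ and $2b(g)$. Let $\mathsf C':S'\to H'$ be the restriction of $\mathsf C$ followed by the Hecke projection. By Proposition 5.4,
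$$\operatorname{rank}\mathsf C'\geq\mu-3b(g).$$
Hence $\mathsf C'$ is non-zero on $S[h]$ for at least $(\mu-3b(g))/\delta$ forms $h\notin\mathcal B(g)$.

For each such $h$, choose $\beta\in S[h]$ and $f\notin\mathcal B(g)$ with $e_f\mathsf C\beta\neq0$. The projector $e_f$ commutes with $\varphi$, so
$$e_f\mathsf C\beta=\pm\big(a_p(f)^2-a_p(h)^2\big)\,U^2(P_g*P_h)(\varphi)\,e_f\xi(\alpha,\beta).$$
The first factor is non-zero, so $f$ is not a twist of $h$ by (2.1). As $f$ and $h$ lie outside $\mathcal B(g)$, the triple $(f,g,h)$ is generic. Moreover $e_f\xi(\alpha,\beta)\neq0$. By Lemma 3.2, $\kappa(f,g,h)$ has non-zero restriction to $G_{\mathbb Q_p}$. ∎
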